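\documentclass[12pt,draftcls,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,cite}

\newtheorem{thm}{Theorem}
\newtheorem{definition}[thm]{Definition}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sph}[1]{\mathbb{S}^{#1}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vv}{\boldsymbol{v}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\spn}{span}
\newcommand{\myparagraph}[1]{\smallskip\noindent\textbf{\emph{#1.}}}

\begin{document}

\title{Stable Cycles in Spheres with Pinched Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Lawson and Simons conjectured that a closed, simply connected, strictly $1/4$-pinched Riemannian manifold contains no stable cycles. We show that this is false when pinching is understood pointwise, as in the sphere theorems of Micallef--Moore and Brendle--Schoen, and that no larger constant repairs it. For every $n\geq3$ and $\delta<1$ we construct a pointwise $\delta$-pinched metric on $\Sph{n}$ with a stable integral $1$-cycle, which for odd $n$ is a simple closed geodesic. We also construct stable integral $2$-cycles in pointwise $1/4$-pinched spheres. For global pinching we do not settle the conjecture, but we obtain a stable closed geodesic on $\Sph{3}$ beyond the constant $1/5$ reached by the Berger spheres. The first two results treat a cycle as a network and bound its second variation one edge at a time, as in the analysis of Riemannian consensus.
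\end{abstract}

\section{INTRODUCTION}

\IEEEPARstart{A}{n} elastic loop stretched around a round sphere always slips off. Lawson and Simons \cite{LS} proved that the same happens to every cycle of dimension $0<k<n$ in the round $\Sph{n}$, however singular: some flow of diffeomorphisms decreases its mass. In other words, no such cycle is \emph{stable}. In the same 1973 paper they conjectured that this remains true in every closed, simply connected, strictly $1/4$-pinched manifold. Since each nonzero homology class contains a mass minimizer, the conjecture would give a variational explanation of the sphere theorem.

The word ``pinched'' has two standard meanings. \emph{Global} pinching, the classical one, compares any two sectional curvatures of the manifold. \emph{Pointwise} pinching compares only curvatures at the same point. The sphere theorem was extended to pointwise pinching by Ruh \cite{Ruh} for constants near $1$, and by Micallef and Moore \cite{MM} and Brendle and Schoen \cite{BS} for the constant $1/4$. Topology therefore produces no stable cycles under either hypothesis, and the conjecture is meaningful for both.

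\myparagraph{Prior work}
Howard \cite{Howard} excluded stable varifolds and stable harmonic maps under global pinching close enough to $1$, and Okayasu \cite{Okayasu} obtained a dimension-free constant for harmonic maps. Under pointwise $1/4$-pinching there are no stable minimal two-spheres \cite{MM}. In even dimensions there are no stable closed geodesics, by Synge's argument \cite{doCarmo}. Franz and Trinca \cite{FT} excluded stable minimal submanifolds of dimension $2\leq k\leq n-\delta^{-1}$ in $\delta$-pinched spheres conformal to the round one. Hu and Wei \cite{HW} excluded stable minimal submanifolds in Euclidean hypersurfaces with sectional curvature $1/5<K\leq1$.

In the other direction, Berger spheres can contain stable closed geodesics \cite{Ziller,TU}. Their Hopf circles have nonnegative second variation only when the pinching ratio is at most $1/5$. Cheng constructed stable geodesic nets \cite{Cheng1} and stable closed geodesics \cite{Cheng2} in convex hypersurfaces, by controlling parallel transport and making the curvature along the net small. His work is the closest to ours, but it gives no pinching. We know of no earlier stable cycle in a sphere with pinching ratio above $1/5$, in either sense.

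\myparagraph{Paper contributions}
We settle the pointwise form of the conjecture in the negative. First, for every $n\geq3$ and \emph{every} $\delta<1$, we find a pointwise $\delta$-pinched metric on $\Sph{n}$ with a stable integral $1$-cycle (Theorem~\ref{thm:one}). For odd $n$ the cycle is a smooth simple closed geodesic. Hence, unlike the sphere theorem, the theorems of Howard and Okayasu have no pointwise version for any constant. Second, we show that the failure is not confined to curves: in every odd dimension $n\geq261$, some pointwise $1/4$-pinched sphere contains a stable integral $2$-cycle (Theorem~\ref{thm:two}). Third, we find a metric on $\Sph{3}$ with $1/5<K\leq1$ and a stable closed geodesic (Theorem~\ref{thm:global}). This passes the Berger threshold, but it does not reach $1/4$, and we leave the global form of the conjecture open.

The form of our estimate for geodesic nets follows Tron, Afsari and Vidal \cite[\S IV-B]{TAV}. To analyze consensus on a manifold, they bound the Hessian of a network cost by comparing each edge with a constant curvature model, so that only the velocities at its endpoints remain, and then sum using the vertex degrees. They need upper bounds, to choose a step size. We need lower bounds, and our estimate for networks whose edges are tori has a similar shape. We combine these bounds with a local change of curvature which is an instance of Gromov's local flexibility principle \cite{Gromov}, proved in general by B\"ar and Hanke \cite{BH}. That pointwise pinching does not control the variation of curvature from point to point was observed by Gribkov \cite{Gribkov}.

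\myparagraph{Paper outline}
Notation and standard formulas are collected in \S\ref{sec:background}. Two ways of modifying a metric are given in \S\ref{sec:modify}. The pointwise counterexamples occupy \S\ref{sec:one} and \S\ref{sec:two}, and the globally pinched example is in \S\ref{sec:global}. The Appendix contains the proofs of two technical statements.

\section{MATHEMATICAL BACKGROUND}
\label{sec:background}

Throughout, $(\M,g)$ is a closed Riemannian manifold of dimension $n\geq3$, and all metrics are smooth.

\subsection{Review of curvature conditions}

An \emph{algebraic curvature tensor} is a $4$-linear form with the symmetries of the Riemann tensor, including the first Bianchi identity. Our sign convention is that $R(u,v,v,u)$ is the sectional curvature for orthonormal $u,v$. These values determine $R$. We write $K_{\min}$ and $K_{\max}$ for their extremes, and
\[
I(u,v,y,z)=\ip{v}{y}\ip{u}{z}-\ip{u}{y}\ip{v}{z}
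\]
for the tensor of constant curvature one.

Let $0<\delta<1$. A metric is \emph{pointwise $\delta$-pinched} if $K_{\min}>\delta K_{\max}$ at each point. This forces positive curvature. It is \emph{globally $\delta$-pinched} if $\min_\M K_{\min}>\delta\max_\M K_{\max}$.

\begin{definition}
A set $\cC$ of algebraic curvature tensors on $\R^n$ is \emph{admissible} if it is open, convex and $O(n)$-invariant, and contains $\sigma I$ for all $0<\sigma\leq1$. A metric \emph{satisfies} $\cC$ if its curvature tensor, read in any orthonormal frame, lies in $\cC$.
\end{definition}

The set $\{K_{\min}>\delta K_{\max}\}$ is admissible, because $K_{\min}-\delta K_{\max}$ is a concave function of $R$. So is its intersection with $\{K_{\max}<1+\eps\}$, and so is the analogous pinching condition on the eigenvalues of the curvature operator.

\subsection{Review of stable cycles}

We use stability under ambient flows, as in \cite{LS}.

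\begin{definition}
A nonzero current or varifold $T$ is \emph{stable} if, for every smooth vector field $X$ on $\M$ with flow $\Phi_r$, the mass of $(\Phi_r)_\#T$ is at least the mass of $T$ for all sufficiently small $|r|$.
\end{definition}

Only two elementary kinds of $T$ will occur. The first is a \emph{geodesic net}: a finite graph embedded with geodesic edges, such that the outgoing unit tangents add up to zero at every vertex. Its mass is its length. The second is a finite sum of closed, oriented, embedded minimal $k$-submanifolds which meet in sets of zero $k$-volume. This is an integral cycle, and its mass is its total volume.

In both cases the first variation of mass vanishes, and the second variation is \cite{Simons}
\begin{equation}
\label{eq:Q}
Q(X)=\sum_\Sigma\int_\Sigma\Bigl(|\nabla^\perp V|^2-|\ip{A}{V}|^2-\sum_{j=1}^k R(V,\tau_j,\tau_j,V)\Bigr).
\end{equation}
Here $\Sigma$ runs over the edges or the submanifolds, $V$ is the component of $X$ normal to $\Sigma$, $A$ is the second fundamental form, and $\{\tau_j\}$ is an orthonormal tangent frame. For a net, the endpoint terms involving $\nabla_XX$ cancel at each vertex.

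We call $T$ \emph{strictly stable} if $Q(X)>0$ unless $V\equiv0$ on every piece. If $V\equiv0$, the flow of $X$ preserves $T$. Hence a strictly stable $T$ is stable.

\subsection{Examples of manifolds}
\label{sec:examples}

\myparagraph{The round sphere}
Let $g_1$ be the unit round metric. Fix $p\in\Sph{n}\subset\R^{n+1}$, and identify the tangent spaces at $p$ and $-p$ with $p^\perp=\R^n$. A unit vector $u\in\R^n$ defines the \emph{meridian} $p\cos s+u\sin s$, $0\leq s\leq\pi$. Its outgoing tangent is $u$ at both ends. Its normal space is always $u^\perp\subset\R^n$, and parallel transport along it is the identity on $u^\perp$.

\myparagraph{The Berger spheres}
On $\Sph{2N-1}\subset\C^N$, call a tangent vector at $z$ \emph{horizontal} if it is orthogonal to $\ii z$. For $0<t\leq1$, the metric $g_t$ is obtained from $g_1$ by multiplying the squared length of $\ii z$ by $t$. The Hopf map is a Riemannian submersion for each $t$, with the same base metric. The field $\xi=\ii z/\sqrt t$ is a unit Killing field, and (see \cite[Ch.~9]{Besse} or \cite{TU})
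\begin{gather}
\nabla_Y\xi=\sqrt t\,\ii Y\quad\text{for horizontal }Y,\label{eq:berger1}\\
R(\xi,\cdot,\cdot,\cdot)=t\,I(\xi,\cdot,\cdot,\cdot),\qquad t\leq K\leq4-3t.\label{eq:berger2}
\end{gather}

\section{MODIFYING A METRIC ALONG A SUBMANIFOLD}
\label{sec:modify}

Minimality, and the first two terms of \eqref{eq:Q}, depend only on the metric and its first derivatives along $\Sigma$. The next statement lets us change the third term while keeping these data and the curvature condition.

\begin{proposition}
\label{prop:surgery}
Let $g$ satisfy an admissible set $\cC$. Let $\Sigma\subset\M$ be an embedded submanifold of positive codimension, without boundary but not necessarily compact. Let $E$ be a smooth, compactly supported field of algebraic curvature tensors on $T\M|_\Sigma$ such that
\begin{enumerate}
\item $E(a,b,\cdot,\cdot)=0$ whenever $a$ and $b$ are tangent to $\Sigma$;
\item $R+E\in\cC$ at every point of $\Sigma$.
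\end{enumerate}
Then there is a metric $\tilde g$ satisfying $\cC$ which agrees with $g$ to first order along $\Sigma$ and has curvature $R+E$ there. Moreover, $\tilde g-g$ can be made arbitrarily $C^1$-small and supported arbitrarily near the support of $E$.
\end{proposition}

The proof is in the Appendix. When $\Sigma$ is a curve, the first hypothesis holds automatically.

We also need to adjust parallel transport. For an oriented edge $e$ of a geodesic net, let $P_e$ be the parallel transport between the normal spaces at its two ends.

\begin{lemma}
\label{lem:twist}
For every small skew-symmetric map $B$ of the initial normal space of $e$, there is a metric $g_B$ in which $e$ is still a geodesic, with normal transport $P_e\exp(-B)$. It equals $g$ outside a prescribed neighborhood of an interior point of $e$, and $g_B\to g$ smoothly as $B\to0$.
\end{lemma}

\begin{IEEEproof}
Take Fermi coordinates $(s,y)$ about a short subarc, using a parallel normal frame. Choose a smooth function $\beta$, compactly supported in this chart, with $\int\beta(s,0)\,ds=1$. Put $g_B=g+2\beta\,\ip{By}{dy}\,ds$. On the axis $g_B=g$, and the only nonzero first derivatives of its coefficients are $\partial_j(g_B)_{0i}=\beta B_{ij}$. Since $B$ is skew, on the axis we get $\nabla_{\partial_s}\partial_s=0$ and $\nabla_{\partial_s}\partial_j=\beta\sum_iB_{ij}\partial_i$. So parallel normal fields solve $y'=-\beta By$, which gives the claim.
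\end{IEEEproof}

\section{STABLE CYCLES OF DIMENSION ONE}
\label{sec:one}

The construction has three steps.
\begin{enumerate}
\item We bound the second variation of a net by a quadratic form in the velocities of its vertices (\S\ref{sec:bound}).
\item We show that a net can be made stable whenever this form is definite (\S\ref{sec:stabilize}).
\item We find such nets in nearly round spheres (\S\ref{sec:counter}).
\end{enumerate}

\subsection{A lower bound on the second variation}
\label{sec:bound}

Let $\Gamma$ be a geodesic net with vertices $x_i$ and maximum degree $\deg(\Gamma)$. A simple closed geodesic is regarded as one loop at one vertex. Orient the edges arbitrarily. Write $\ell_e$ for the length of $e$, $\ell_{\max}$ for the largest length, and $\pi_e$ for the projection onto the normal space of $e$.

Let $\cV_i=T_{x_i}\M$ if $x_i$ has degree at least three. If $x_i$ has degree two, let $\cV_i$ be the normal space of $\Gamma$ there. For $\vv=(v_i)\in\bigoplus_i\cV_i$, define
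\begin{equation}
\varphi(\vv)=\sum_{e:\,i\to j}\frac{1}{\ell_e}\,|P_e\pi_ev_i-\pi_ev_j|^2.
\end{equation}
This is a consensus cost for velocities, in which neighbors compare their states through parallel transport. It is a variant of the graph connection Laplacian \cite{BSS}, from whose theory we borrow the next term.

\begin{definition}
The net is \emph{frustrated} if $\varphi(\vv)\geq\lambda|\vv|^2$ for some $\lambda>0$ and all $\vv$.
\end{definition}

\begin{proposition}
\label{prop:bound}
Let $\Gamma$ be frustrated with constant $\lambda$. Suppose that $\int_e\max\{K_{\max},0\}\leq\eta$ for every edge $e$, where
\begin{equation}
\label{eq:eta}
2\eta\Bigl(\ell_{\max}+\frac{\deg(\Gamma)}{\lambda}\Bigr)<1.
\end{equation}
Then $\Gamma$ is strictly stable.
\end{proposition}

\begin{IEEEproof}
Given $X$, let $v_i$ be the projection of $X(x_i)$ onto $\cV_i$. Put $D_e=\int_e|\nabla V|^2$ and $D=\sum_eD_e$. On an edge from $x_i$ to $x_j$, the end values of $V$ are $\pi_ev_i$ and $\pi_ev_j$. In a parallel frame, the Cauchy--Schwarz inequality gives
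\[
\frac{1}{\ell_e}|P_e\pi_ev_i-\pi_ev_j|^2\leq D_e,\qquad \max_e|V|^2\leq2|v_i|^2+2\ell_eD_e.
\]
By the first inequality, $\lambda|\vv|^2\leq\varphi(\vv)\leq D$. By the second, $e$ contributes at least $D_e-2\eta(|v_i|^2+\ell_eD_e)$ to \eqref{eq:Q}. Summing over the edges,
\[
Q(X)\geq(1-2\eta\ell_{\max})D-2\eta\deg(\Gamma)|\vv|^2\geq\Bigl(1-2\eta\ell_{\max}-\frac{2\eta\deg(\Gamma)}{\lambda}\Bigr)D.
\]
This is positive unless $D=0$. In that case $\vv=0$ and $V$ is parallel on each edge, so $V\equiv0$.
\end{IEEEproof}

\subsection{Stabilizing a frustrated net}
\label{sec:stabilize}

In a nearly round sphere $\lambda$ will be tiny, and \eqref{eq:eta} will fail. However, $\lambda$ depends only on first derivatives of the metric, so we can fix it first and reduce $\eta$ afterwards.

\begin{thm}
\label{thm:stabilize}
Let $g$ satisfy an admissible set $\cC$, and let $\Gamma$ be a frustrated geodesic net. Then $\Gamma$ is a strictly stable geodesic net for some metric $\tilde g$ satisfying $\cC$. The difference $\tilde g-g$ can be made arbitrarily $C^1$-small and supported arbitrarily near $\Gamma$.
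\end{thm}

\begin{IEEEproof}
Fix $\eta>0$ satisfying \eqref{eq:eta}, and let $\Delta>0$ be an upper bound for the curvature of $g$. Let $\Sigma$ be the union of the open edges. Choose $\sigma\in(0,1]$ and a smooth, compactly supported $\psi:\Sigma\to[0,1]$ such that, for every edge,
\[
\sigma\ell_e+\Delta\int_e(1-\psi)\leq\eta.
\]
Put $E=\psi\,(\sigma I-R)$. Then $R+E=(1-\psi)R+\psi\sigma I$ lies in $\cC$ by convexity. Apply Proposition~\ref{prop:surgery}, with support away from the vertices. The new metric agrees with $g$ to first order along $\Gamma$. Thus $\Gamma$ is still a geodesic net, with the same $\ell_e$, $P_e$ and $\lambda$. Along $\Gamma$ we now have $K_{\max}\leq(1-\psi)\Delta+\sigma$, so Proposition~\ref{prop:bound} applies.
\end{IEEEproof}

\subsection{Counterexamples for every pinching constant}
\label{sec:counter}

The following is our first main result.

\begin{thm}
\label{thm:one}
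Let $n\geq3$ and $0<\delta<1$. There is a pointwise $\delta$-pinched metric on $\Sph{n}$ with a strictly stable geodesic net $\Gamma$, where $\Gamma$ can be taken to be
\begin{enumerate}
\item a simple closed geodesic, if $n$ is odd;
\item two simple closed geodesics crossing at two points, if $n$ is even;
\item a theta graph, that is, three edges joining two vertices, if $n$ is even.
\end{enumerate}
In the first two cases $\Gamma$ carries a stable integral $1$-cycle. The metric can be made to satisfy any admissible set $\cC$, to be arbitrarily $C^1$-close to $g_1$, and to equal $g_1$ outside any neighborhood of $\Gamma$.
\end{thm}

\begin{IEEEproof}
Start with a net in the round sphere. By Lemma~\ref{lem:twist}, we can compose the transport along each edge with any rotation near the identity. The resulting metric satisfies $\cC$, because $\cC$ is open and contains $I$. By Theorem~\ref{thm:stabilize}, it suffices to find arbitrarily small rotations that make the net frustrated. We use repeatedly that an even-dimensional space has arbitrarily small rotations with no nonzero fixed vector.

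\emph{Case 1.} Take a great circle. Its normal space has even dimension $n-1$, so we can arrange that $P_e$ fixes no nonzero vector. Then $\varphi(v)=|P_ev-v|^2/2\pi$ is definite.

In the other cases $\Gamma$ consists of meridians. Let $e_1,\ldots,e_n$ be the standard basis of $\R^n$, and let $a,b\in\R^n$ be the velocities at $p$ and $-p$. If $O_u\in SO(u^\perp)$ is the modified transport along the meridian with direction $u$, then $\varphi(a,b)=0$ means that
\begin{equation}
\label{eq:agree}
O_u\pi_ua=\pi_ub\quad\text{for every meridian of }\Gamma.
\end{equation}

\emph{Case 2.} Use the directions $\pm e_1,\pm e_2$. Let $O_{-e_1}$ and $O_{-e_2}$ be the identity. Choose $O_{e_1}$ with fixed space $\R e_3$ and $O_{e_2}$ with fixed space $\R e_4$, which is possible since $n-2$ is even. Equations \eqref{eq:agree} for $\pm e_1$ give $a\in\spn(e_1,e_3)$, and those for $\pm e_2$ give $a\in\spn(e_2,e_4)$. So $a=0$. Then $\pi_{e_1}b=\pi_{e_2}b=0$, and $b=0$.

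\emph{Case 3.} Use unit vectors $u_1,u_2,u_3\in\spn(e_1,e_2)$ with zero sum, and write $O_i$ and $\pi_i$ for the corresponding maps. We have $u_i^\perp=\R\nu_i\oplus W$, where $\nu_i\in\spn(e_1,e_2)$ is a unit vector and $W=\spn(e_3,\ldots,e_n)$. Let $\rho$ be the reflection of $u_1^\perp$ which negates $\nu_1$ and fixes $W$.

Let $O_3$ be the identity. For $i=1,2$, start with a small rotation of $u_i^\perp$ whose fixed space is $\R\nu_i$. Conjugate it slightly to obtain $O_i$ with fixed space $\R(\nu_i+\eps e_{i+2})$, $\eps>0$. The map $\rho O_1$ has no nonzero fixed vector before the conjugation, and hence none after it if $\eps$ is small.

Assume \eqref{eq:agree}. The third meridian gives $b-a\in\R u_3$. So $\pi_1a$ and $\pi_1b$ have the same $W$-component. They also have the same length, and therefore $\pi_1b$ equals $\pi_1a$ or $\rho\pi_1a$. In the latter case $\rho O_1$ fixes $\pi_1a$, so both vectors vanish. In either case $\pi_1(b-a)=0$, which forces $b=a$. Now $O_i$ fixes $\pi_ia$, so
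\[
a\in\spn(u_1,\nu_1+\eps e_3)\cap\spn(u_2,\nu_2+\eps e_4)=\{0\}.
\]
Thus the net is frustrated in all three cases.
\end{IEEEproof}

For even $n$ the vertices cannot be avoided, since every closed geodesic is then unstable by Synge's argument. For odd $n$ the example does not depend on the particular definition of stability. By White's theorem \cite{White}, a strictly stable closed embedded minimal submanifold minimizes mass in its homology class within some tubular neighborhood.

\subsection{Consequences in odd dimensions}

\begin{corollary}
If $n$ is odd, every pointwise $\delta$-pinched metric on $\M$ is a $C^1$-limit of pointwise $\delta$-pinched metrics that have a closed geodesic with positive definite second variation on normal fields.
\end{corollary}

\begin{IEEEproof}
By Synge's theorem $\M$ is orientable, and by the Lyusternik--Fet theorem it has a prime closed geodesic. Its normal holonomy lies in $SO(n-1)$, so the fixed space has even dimension. Lemma~\ref{lem:twist} removes this fixed space by an arbitrarily small change of metric. The proofs of Proposition~\ref{prop:bound} and Theorem~\ref{thm:stabilize} now apply to normal fields along the geodesic. All modifications are made away from its finitely many self-intersections.
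\end{IEEEproof}

\begin{corollary}
Let $n$ be odd, and give $\Sph{n}$ a metric from Theorem~\ref{thm:one}.
\begin{enumerate}
\item For every closed Riemannian manifold $Y$, there is a nonconstant stable harmonic map $\Sph{1}\times Y\to\Sph{n}$.
\item For all large $m$, the ring consensus cost $\frac12\sum_{i\in\mathbb{Z}/m}d^2(x_i,x_{i+1})$ has a local minimizer at which the states do not agree.
\end{enumerate}
\end{corollary}

\begin{IEEEproof}
Let $\gamma$ be the stable geodesic, with unit speed and length $L$. The second variation of its energy along $V+f\dot\gamma$ is $Q(V)+\int(f')^2$. On continuous, piecewise smooth fields this form is nonnegative, and it vanishes only on $\R\dot\gamma$. For the first claim, take $(s,y)\mapsto\gamma(s)$ and integrate over $Y$. Derivatives in the $Y$ directions only add a nonnegative term.

For the second claim, space the $x_i$ equally along $\gamma$, with $L/m$ below the injectivity radius. Such configurations form a circle of critical points. The Hessian at each of them is $L/m$ times the above form, restricted to broken Jacobi fields. It is positive definite transversally to the circle, so these points are local minimizers.
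\end{IEEEproof}

The passage from locally shortest loops to stable ring configurations is due to Markdahl \cite{Markdahl}.

\section{STABLE CYCLES OF DIMENSION TWO}
\label{sec:two}

Along a surface, Proposition~\ref{prop:surgery} cannot change the curvature of the tangent plane. The other curvatures can therefore be lowered only to about a quarter of that value, and a small amount of holonomy no longer suffices. We start instead from a Berger sphere, and use surfaces whose tangent planes have the least curvature available.

\begin{thm}
\label{thm:two}
For every odd $n\geq261$ there is a pointwise $0.252$-pinched metric on $\Sph{n}$ with a strictly stable integral $2$-cycle. The cycle is a finite sum of embedded minimal tori.
\end{thm}

In this section $n=2N-1$ with $N\geq131$, and
\[
t=\frac{23}{40},\qquad c=\frac{29}{200},\qquad\cC=\{K_{\min}>0.252\,K_{\max}\}.
\]
By \eqref{eq:berger2}, $g_t$ satisfies $\cC$, since $t/(4-3t)=23/91>0.252$.

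\subsection{A complete network of tori}

Let $e_1,\ldots,e_N$ be the standard basis of $\C^N$, and let $C_p=\{e^{\ii\theta}e_p\}$ be the Hopf circle through $e_p$. For $p<q$, define
\[
\Sigma_{pq}=\{e^{\ii\theta}(e_p\cos s+e_q\sin s):\ 0\leq s\leq\pi,\ \theta\in\R/2\pi\mathbb{Z}\}.
\]
This is an embedded torus, with the global orthonormal frame $\tau=\partial_s$, $\xi=\partial_\theta/\sqrt t$. It contains $C_p$ at $s=0,\pi$ and $C_q$ at $s=\pi/2$. Different tori meet only along these circles. We consider the integral cycle $T=\sum_{p<q}\Sigma_{pq}$, which is a complete graph with circles for vertices and tori for edges.

The integral curves of $\tau$ and $\xi$ are geodesics, and \eqref{eq:berger1} gives $A(\tau,\xi)=\sqrt t\,\ii\tau$. Hence $\Sigma_{pq}$ is minimal. Its normal bundle is $\R\,\ii\tau\oplus W$, where $W=\bigoplus_{l\neq p,q}\C e_l$. We write normal fields as
\[
V=f\,\ii\tau+w,\qquad f:\Sigma_{pq}\to\R,\quad w:\Sigma_{pq}\to W.
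\]
Then $|\ip{A}{V}|^2=2tf^2$.

The splitting is parallel, because the isometry that negates $W$ fixes $\Sigma_{pq}$ pointwise. The horizontal part of the derivative of a horizontal field in a horizontal direction does not depend on $t$, so $\nabla_\tau w=w_s$, as in the round metric. The Lie derivative of $w$ along $\ii z$ is $w_\theta-\ii w$. Adding $\nabla_w\xi$ from \eqref{eq:berger1} to the Lie derivative along $\xi$ gives
\[
\nabla_\xi w=t^{-1/2}\bigl(w_\theta-\ii(1-t)w\bigr).
\]
The distance from $1-t$ to the integers is $1-t$. Fourier expansion in $\theta$ therefore yields
\begin{equation}
\label{eq:hopfgap}
\int_{\Sigma_{pq}}|\nabla_\xi w|^2\geq\frac{(1-t)^2}{t}\int_{\Sigma_{pq}}|w|^2=\frac{289}{920}\int_{\Sigma_{pq}}|w|^2.
\end{equation}

The curvature that we wish to prescribe along $\Sigma_{pq}$ is
\[
R'=cI+(t-c)I^\top,
\]
where $I^\top$ is $I$ evaluated on the tangential projections of its arguments. Its sectional curvatures lie in $[c,t]$, and $c/t=29/115>0.252$. So $R'\in\cC$. Moreover, by \eqref{eq:berger2},
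\begin{equation}
\label{eq:compatible}
R'(\xi,\tau,\cdot,\cdot)=t\,I(\xi,\tau,\cdot,\cdot)=R(\xi,\tau,\cdot,\cdot).
\end{equation}

Let $Q'_{pq}$ be the term of \eqref{eq:Q} for $\Sigma_{pq}$, with $R$ replaced by $R'$. Its curvature term is $2c|V|^2$. We have $2t+2c=1.44$ and $289/920-2c>0.0241$. Discarding the $\xi$-derivative of $f$ and using \eqref{eq:hopfgap}, we get
\begin{equation}
\label{eq:Qprime}
Q'_{pq}\geq\int_{\Sigma_{pq}}\bigl(f_s^2-1.44f^2+|w_s|^2+0.0241|w|^2\bigr).
\end{equation}
Each torus alone is unstable in the direction $\ii\tau$. Along the circles, however, this direction belongs to the space $W$ of many other tori, which resist the motion.

\subsection{A lower bound for a single torus}

We reduce \eqref{eq:Qprime} to the values of $X$ on the two circles. The tool is the following comparison, proved in the Appendix.

\begin{lemma}
\label{lem:collar}
For $0<\mu<2$ and every smooth vector-valued function $y$ on $[0,\pi/4]$,
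\begin{align*}
\int_0^{\pi/4}\bigl(|y'|^2+\mu^2|y|^2\bigr)&\geq\mu\tanh(\mu\pi/4)\,|y(0)|^2,\\
\int_0^{\pi/4}\bigl(|y'|^2-\mu^2|y|^2\bigr)&\geq-\mu\tan(\mu\pi/4)\,|y(0)|^2.
\end{align*}
\end{lemma}

Regard a vector field $X$ as a map into $\C^N$, with components $X_l$. Put $\eps_0=10^{-4}$ and
\[
m_{pl}=\int_{C_p}|X_l|^2\quad(l\neq p),\qquad
\|V\|_{pq}^2=\int_{\Sigma_{pq}}\bigl(f_s^2+f^2+|w_s|^2+|w|^2\bigr).
\]

\begin{proposition}
\label{prop:torus}
For every $X$ and all $p<q$,
\[
Q'_{pq}\geq\eps_0\|V\|_{pq}^2+2(1-\eps_0)\Bigl(0.018\sum_{l\neq p,q}(m_{pl}+m_{ql})-2.31\,(m_{pq}+m_{qp})\Bigr).
\]
\end{proposition}

\begin{IEEEproof}
From \eqref{eq:Qprime},
\[
Q'_{pq}\geq\eps_0\|V\|_{pq}^2+(1-\eps_0)\int_{\Sigma_{pq}}\Bigl(f_s^2-\frac{16}{9}f^2+|w_s|^2+0.024|w|^2\Bigr).
\]
Cut the torus at the multiples of $\pi/4$ in $s$. This gives four collars, two adjacent to $C_p$ and two adjacent to $C_q$. In each collar, apply Lemma~\ref{lem:collar} along the $s$-lines, starting from the circle. For $w$ we take $\mu^2=0.024$, and $\tanh x\geq x-x^3/3$ gives $\mu\tanh(\mu\pi/4)>0.018$. For $f$ we take $\mu=4/3$, and $\mu\tan(\mu\pi/4)=4/\sqrt3<2.31$.

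It remains to identify the boundary values. Since $W$ is horizontal, $|w|^2=\sum_{l\neq p,q}|X_l|^2$. On $C_p$, the horizontal unit vector $\ii\tau$ lies in $\C e_q$, so $|f|\leq|X_q|$. Likewise $|f|\leq|X_p|$ on $C_q$.
\end{IEEEproof}

\subsection{Summation over the network}

\begin{IEEEproof}[Proof of Theorem~\ref{thm:two}]
Sum Proposition~\ref{prop:torus} over all pairs. Each $m_{pl}$ appears with a negative coefficient once, for the pair $\{p,l\}$. It appears with a positive coefficient for the other $N-2$ pairs containing $p$. Since $0.018(N-2)\geq2.322>2.31$,
\begin{equation}
\label{eq:sum}
\sum_{p<q}Q'_{pq}\geq\eps_0\sum_{p<q}\|V\|_{pq}^2.
\end{equation}

Let $\Sigma$ be the union of the tori with the circles removed. Choose a smooth, compactly supported $\psi:\Sigma\to[0,1]$ which equals $1$ wherever the $s$-distance to the circles is at least $10^{-6}$. By \eqref{eq:compatible} and convexity, $E=\psi\,(R'-R)$ meets the hypotheses of Proposition~\ref{prop:surgery}. We apply it with support away from the circles. The new metric satisfies $\cC$. In it the tori are still minimal, with the same induced metric, second fundamental form and normal connection.

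The curvature along the tori is now $R'+(1-\psi)(R-R')$. Since $2(4-3t)<5$, the actual second variation satisfies
\[
Q(X)\geq\sum_{p<q}\Bigl(Q'_{pq}-5\int_{\Sigma_{pq}}(1-\psi)|V|^2\Bigr).
\]
On an interval of length $\pi/4$ we have $\max|y|^2\leq\frac4\pi\int|y|^2+2\int|y||y'|\leq3\int(|y|^2+|y'|^2)$. Applying this to $y=(f,w)$ in each collar gives $\int_{\Sigma_{pq}}(1-\psi)|V|^2\leq3\cdot10^{-6}\|V\|_{pq}^2$. Together with \eqref{eq:sum},
\[
Q(X)\geq(10^{-4}-15\cdot10^{-6})\sum_{p<q}\|V\|_{pq}^2.
\]
Hence $T$ is strictly stable.
\end{IEEEproof}

\section{A STABLE CLOSED GEODESIC UNDER GLOBAL PINCHING}
\label{sec:global}

The metrics above are not globally $1/4$-pinched, because their curvature is small along the cycle. For closed geodesics this cannot be avoided. If $\M$ is simply connected and $1/4<K\leq1$, Klingenberg's estimate \cite[Ch.~13]{doCarmo} gives every closed geodesic length at least $2\pi$, so it contains conjugate points and is unstable. The next result shows that, on $\Sph{3}$, the optimal global constant for closed geodesics lies in $(1/5,1/4]$.

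\begin{thm}
\label{thm:global}
For some $\delta>1/5$, there is a globally $\delta$-pinched metric on $\Sph{3}$ with a strictly stable simple closed geodesic.
\end{thm}

\begin{IEEEproof}
\emph{A family of metrics.} Let $F,\ell,b$ be smooth functions on $[-1,1]$. Assume that $\ell,b>0$, and that $F$ is positive in the interior with simple zeros at $\pm1$. Let $a$ be a primitive of $2b/\ell$, and put
\[
g=\frac{dx^2}{F}+F\,d\alpha^2+\ell^2(d\zeta+a\,d\alpha)^2.
\]
Set $c_\pm=2/|F'(\pm1)|$ and $Y_\pm=c_\pm(\partial_\alpha-a(\pm1)\partial_\zeta)$. Divide the $(\alpha,\zeta)$-plane by the lattice generated by $2\pi Y_+$ and $2\pi Y_-$, and collapse the orbits of $Y_\pm$ at $x=\pm1$. The resulting manifold is $\Sph{3}$.

Near $x=1$, use the distance $r$ to $\{x=1\}$, the angle $\vartheta=\alpha/c_+$, and $s=\ell(1)(\zeta+a(1)\alpha)$. Then $1-x=r^2/(2c_+)+O(r^4)$ is a smooth function of $r^2$, and
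\[
g=dr^2+\bigl(r^2+O(r^4)\bigr)d\vartheta^2+\bigl(1+O(r^2)\bigr)\Bigl(ds-\bigl(b(1)r^2+O(r^4)\bigr)d\vartheta\Bigr)^2,
\]
with all coefficients smooth in $r^2$. So $g$ is smooth at $x=1$, and similarly at $x=-1$.

The circle $\gamma=\{x=1\}$ is the zero set of the Killing field $Y_+$, hence a geodesic. As in Lemma~\ref{lem:twist}, parallel normal vectors along $\gamma$ turn in $\vartheta$ at rate $b(1)$. The period $2\pi Y_-$ goes once around $\gamma$ and advances $\vartheta$ by $2\pi c_-/c_+$. Therefore the length of $\gamma$ and, up to sign, its holonomy angle are
\begin{equation}
\label{eq:Ltheta}
L=2\pi c_-\,\ell(1)\int_{-1}^1\frac{2b}{\ell}\,dx,\qquad\Theta=2\pi\frac{c_-}{c_+}-b(1)L.
\end{equation}

In the orthonormal coframe given by the three terms of $g$, the structure equations yield
\begin{equation}
\label{eq:curv3}
K_{12}=-\frac{F''}{2}-3b^2,\qquad
K_{13}=b^2-\frac{2F\ell''+F'\ell'}{2\ell},\qquad
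K_{23}=b^2-\frac{F'\ell'}{2\ell}.
\end{equation}
The only off-diagonal entry of the curvature operator couples the planes $12$ and $13$, and has absolute value $\sqrt F\,|(\ell^2b)'|/\ell^2$. The choice $F=8(1-x^2)$, $\ell=b=1$ is a Berger sphere with $1\leq K\leq5$ and $L=\Theta=\pi$.

\emph{The perturbation.} Define the polynomials
\[
u=\frac{35}{4}x^4,\qquad\beta=1+\frac{45}{2}(1-x)^4+420x^2(1-x^2)-140x^4.
\]
For small $\eps>0$, take $\ell=1+\eps u$ and $b=1+\eps\beta$, and define $F$ by $-F''/2=8+6\eps\beta$ and $F(\pm1)=0$. By \eqref{eq:curv3}, uniformly in $x$,
\begin{align*}
K_{12}&=5+O(\eps^2),\\
K_{13}&=1+\eps\bigl(2+45(1-x)^4\bigr)+O(\eps^2),\\
K_{23}&=1+\eps\bigl(2+45(1-x)^4+840x^2(1-x^2)\bigr)+O(\eps^2).
\end{align*}
The off-diagonal entry is $O(\eps)$, and it couples diagonal entries that differ by about $4$. So it moves the eigenvalues by $O(\eps^2)$. It follows that
\[
1+2\eps-O(\eps^2)\leq K\leq5+O(\eps^2)
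\]
on all of $\Sph{3}$. The global pinching ratio thus exceeds $1/5$ for small $\eps$.

\emph{Stability.} Let a bar denote the mean over $[-1,1]$. Direct integration gives
\[
\overline{\beta}=101,\qquad\overline{x\beta}=-48,\qquad\beta(1)=-139,\qquad u(1)-\overline u=7.
\]
Taylor's formula and $F(\pm1)=0$ give $|F'(\pm1)|=16+12\eps\,\overline{(1\pm x)\beta}$. Substituting in \eqref{eq:Ltheta}, and omitting terms of order $\eps^2$,
\begin{align*}
\frac L\pi&=1+\eps\Bigl(u(1)-\overline u+\frac14\overline\beta+\frac34\overline{x\beta}\Bigr)=1-\frac{15}{4}\eps,\\
\frac\Theta\pi&=1+\eps\Bigl(3\,\overline{x\beta}-\beta(1)+\frac{15}{4}\Bigr)=1-\frac54\eps.
\end{align*}
Since $0<\Theta<\pi$, Fourier expansion shows that every normal field on $\gamma$ satisfies $\int|\nabla V|^2\geq(\Theta/L)^2\int|V|^2$. Here $(\Theta/L)^2=1+5\eps+O(\eps^2)$. The planes containing $\dot\gamma$ have curvature $K_{13}(1)=K_{23}(1)=1+2\eps+O(\eps^2)$. Hence $Q\geq(3\eps-O(\eps^2))\int|V|^2$, and $\gamma$ is strictly stable.
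\end{IEEEproof}

In particular, the hypersurface hypothesis in the theorem of Hu and Wei \cite{HW} cannot be dropped, even for metrics on $\Sph{3}$.

\section{CONCLUSIONS}

Pointwise $1/4$-pinching forces a closed, simply connected manifold to be a sphere, but it does not exclude stable cycles. For cycles of dimension one, no pointwise pinching constant does so in any ambient dimension $n\geq3$. For cycles of dimension two, the constant $1/4$ fails in large odd dimensions. Our results leave open the conjecture under global $1/4$-pinching. They also leave open the pointwise question for smooth connected surfaces and for cycles of dimension at least three.

\appendix

\subsection{Prescribing the curvature along a submanifold}

We begin the proof of Proposition~\ref{prop:surgery}. Let $h$ be a symmetric $2$-tensor with $h=0$ and $\nabla h=0$ at a point. The curvature is affine in the second derivatives of the metric, so at that point $g+h$ has curvature $R+\Lambda(\nabla^2h)$, where
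\begin{equation}
\label{eq:linear}
\Lambda(\nabla^2h)(u,v,v,u)=\nabla^2_{u,v}h(u,v)-\tfrac12\nabla^2_{u,u}h(v,v)-\tfrac12\nabla^2_{v,v}h(u,u).
\end{equation}

At a point of $\Sigma$, write $u=a+y$ and $v=b+z$, with $a,b$ tangent and $y,z$ normal. Let $H(y,z;u,v)$ be the multilinear form, symmetric in each pair of arguments, determined by
\[
H(y,y;v,v)=-E(b,y,y,b)-\tfrac43E(b,y,y,z)-\tfrac13E(z,y,y,z).
\]
These are the coefficients of the usual expansion of a metric in Fermi coordinates.

Take a thin normal tube over a relatively compact open subset of $\Sigma$ containing the support of $E$. Choose it so that it meets $\Sigma$ only in the zero section. At the point $\exp_p(y)$ of the tube, define $h$ as the radial parallel transport of $H_p(y,y;\cdot,\cdot)$. Along $\Sigma$ we then have $h=0$, $\nabla h=0$ and $\nabla^2_{u,v}h=2H(y,z;\cdot,\cdot)$. So \eqref{eq:linear} is the sum of
\begin{align*}
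-H(y,y;v,v)&=E(b,y,y,b)+\tfrac43E(b,y,y,z)+\tfrac13E(y,z,z,y),\\
-H(z,z;u,u)&=E(a,z,z,a)+\tfrac43E(a,z,z,y)+\tfrac13E(y,z,z,y),\\
2H(y,z;u,v)&=-E(a,y,z,b)-E(a,z,y,b)\\
&\qquad+\tfrac23E(a,z,z,y)+\tfrac23E(b,y,y,z)+\tfrac13E(y,z,z,y).
\end{align*}
Since $E(y,z,a,b)=0$, the Bianchi identity gives $E(a,y,z,b)=E(a,z,y,b)$. The sum is therefore
\begin{multline*}
E(a,z,z,a)+E(b,y,y,b)+E(y,z,z,y)\\
-2E(a,z,y,b)+2E(a,z,z,y)+2E(b,y,y,z).
\end{multline*}
This equals $E(u,v,v,u)$, because $u\wedge v=a\wedge b+a\wedge z+y\wedge b+y\wedge z$ and $E$ annihilates $a\wedge b$. Thus $\Lambda(\nabla^2h)=E$ along $\Sigma$.

\subsection{Cutting off, and proof of Proposition~\ref{prop:surgery}}

We use a logarithmic cutoff, as in \cite{BH}. Write $\rho=|y|$ on the tube. Fix a smooth $\phi:\R\to[0,1]$ which vanishes on $(-\infty,1]$ and equals $1$ on $[2,\infty)$. For small $r>0$, put
\[
\chi=\phi\Bigl(\frac{\log\rho}{\log r}\Bigr),\qquad\tilde g=g+\chi h.
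\]
Then $\chi=1$ for $\rho\leq r^2$ and $\chi=0$ for $\rho\geq r$. So $\chi h$ extends by zero to a smooth tensor, supported within distance $r$ of the support of $E$. Along $\Sigma$, $\tilde g$ agrees with $g$ to first order and has curvature $R+E$.

With a constant $C$ independent of $r$,
\[
|h|\leq C\rho^2,\quad|\nabla h|\leq C\rho,\quad|\nabla\chi|\leq\frac{C}{\rho\,|\log r|},\quad|\nabla^2\chi|\leq\frac{C}{\rho^2|\log r|}.
\]
Hence, as $r\to0$, we have $\chi h\to0$ in $C^1$, while
\[
\nabla^2(\chi h)=\chi\nabla^2h+O(1/|\log r|).
\]
In particular $\tilde g$ is a metric for small $r$. Let $x=\exp_p(y)$ with $|y|\leq r$ and $p$ in the support of $E$. After radial parallel transport, the curvature of $\tilde g$ at $x$ is
\[
R(p)+\chi(x)E(p)+o(1),
\]
uniformly in $x$. By convexity, the tensors $R(p)+\kappa E(p)$ with $0\leq\kappa\leq1$, read in all orthonormal frames, form a compact subset of $\cC$. Since $\cC$ is open and $\tilde g\to g$ uniformly, $\tilde g$ satisfies $\cC$ at all these points $x$ once $r$ is small. Everywhere else $\tilde g=g$. This proves Proposition~\ref{prop:surgery}.

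\subsection{Proof of Lemma~\ref{lem:collar}}

Let $j>0$ solve $j''=\kappa j$ on $[0,\pi/4]$ with $j'(\pi/4)=0$, and put $q=j'/j$. Then $q'+q^2=\kappa$, so
\[
|y'|^2+\kappa|y|^2=|y'-qy|^2+(q|y|^2)'.
\]
The integral of the left side is therefore at least $-q(0)|y(0)|^2$. The two claims follow by taking $j=\cosh(\mu(\pi/4-s))$ and $j=\cos(\mu(\pi/4-s))$. The latter is positive because $\mu<2$.

\end{document}
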